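\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\T{\mathbb T}
\def\A{\mathcal A}
\def\E{\mathcal E}
\def\K{\mathcal K}
\def\LL{\mathcal L_\hbar}
\def\NN{\mathcal N_\hbar}
\def\bI{\mathbf I}
\def\bJ{\mathbf J}
\def\bY{\mathbf Y}
\def\Op{\mathrm{Op}}
\def\ad{\mathrm{ad}}
\def\om{\omega}
\def\ep{\epsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\qed{\hfill$\Box$\par\medskip}

\begin{document}
\begin{center}
{\large\bf TRUE EIGENFUNCTIONS ON THE KOLMOGOROV TORI\\ OF A PERTURBED HARMONIC OSCILLATOR}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Let $H=P_0(\hbar,\om)+\ep Q$ act in $L^2(\R^l)$, where $P_0$ is the harmonic oscillator with frequencies $\om$, $Q$ is a bounded pseudodifferential operator with analytic symbol, and $\ep$ is small but independent of $\hbar$. Borthwick and Graffi quantized the Kolmogorov normal form at the equilibrium, and obtained the eigenvalues up to $\ep O(|\alpha|\hbar)^2$. We construct the normal form at every Kolmogorov torus, which gives a quantization formula with remainder $\ep\exp(-\hbar^{-a})$. Our main result is that, outside an exponentially small set of parameters, \emph{every} value given by this formula corresponds to one simple, isolated eigenvalue, whose eigenfunction is exponentially close to the quasimode of the torus. This holds for every $Q$ if $l=2$. In any dimension it holds if the average of $Q$ is quasi-convex, and also for almost every $Q$. In these cases, for almost all parameters, the invariant measure of each Kolmogorov torus is a semiclassical measure of eigenfunctions.
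\end{abstract}

\section{Introduction and statement of the results}

Let $l\ge2$, $z=(z_1,\dots,z_l)$, $z_j=(x_j,\xi_j)\in\R^2$ and $I_j=|z_j|^2/2$. Let $\Psi_\phi$, $\phi\in\T^l$, be the time-one flow of $\phi\cdot I$. The angular Fourier components of a function $f(z)$ are
$$
f_k=(2\pi)^{-l}\int_{\T^l}f\circ\Psi_\phi\,e^{-ik\cdot\phi}\,d\phi,\qquad k\in\Z^l .
$$
The average $\bar f:=f_0$ is regarded as a function of $I\in\R^l_+=[0,\infty)^l$. For $s>0$, let $\A_s$ be the space of functions $f=\int e^{ip\cdot z}d\widehat f(p)$, with $\widehat f$ a finite complex measure, such that
$$
\|f\|_s:=\sum_{k\in\Z^l}e^{s|k|}\int e^{s|p|}\,d|\widehat{f_k}|(p)<\infty .
$$
Here $|p|=\sum|p_j|$ with $p_j\in\R^2$, and on $\R^l$ we use the $\ell^1$ norm. We write $\Op$ for the semiclassical Weyl quantization and $\bI_j=\Op(I_j)$. The Hermite functions $\varphi_\alpha$, $\alpha\in\N^l$, satisfy $\bI\varphi_\alpha=I^\alpha\varphi_\alpha$, where $I^\alpha_j=\hbar(\alpha_j+\frac12)$. We study
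\begin{equation}\label{H}
H=P_0(\hbar,\om)+\ep\,\Op(q+tg),\qquad t\in[0,1],
\end{equation}
under the following assumptions.
\begin{itemize}
\item[(A1)] $P_0=\om\cdot\bI$, where $\om$ ranges over a compact cube $\Omega\subset(0,\infty)^l$.
\item[(A2)] $q$ and $g$ are real-valued and belong to $\A_{s_0}$ for some $s_0\in(0,1]$.
\end{itemize}
For $g=0$ this is the operator of \cite{BG} after a dilation of each $x_j$. The dilation takes their symbol class into $\A_{s_0}$, for $s_0$ small.

Fix $\tau>l-1$ and any $\eta>0$. Set $\Sigma=\{y\in\R_+^l:|y|\le\eta\}$, and define $\Sigma'$ in the same way with $\eta+1$ in place of $\eta$. Let
$$
\mathcal D_\gamma=\{\nu\in\R^l:\ |\nu\cdot k|\ge\gamma|k|^{-\tau}\ \ \forall k\in\Z^l\setminus\{0\}\}.
$$
One further assumption will be used only where it is mentioned.
\begin{itemize}
\item[(A3)] The Hessian of $\bar g$ at $I$ is positive definite on $\om^\perp$ whenever $\om\in\Omega$, $I\in\R^l_+$ and $\om\cdot I\le\eta\max_j\om_j$.
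\end{itemize}
All constants may depend on $q,g,s_0,\Omega,\tau,\eta$. None depends on $\ep,\gamma,\hbar,\om,t$, or on the torus. The first theorem describes the tori and their quasimodes.

\begin{theorem}\label{T1}
Assume (A1) and (A2). There are $a,c,\hbar^*>0$ with the following property. If $0<\gamma\le1$ and $0<|\ep|\le c\gamma$, there are functions
$$
\E(y,\hbar)=\om\cdot y+O(\ep),\qquad \nu(y,\hbar)=\om+O(\ep),\qquad y\in\Sigma',\ 0\le\hbar\le\hbar^*,
$$
which also depend on $(\om,t)$ and differ from their values at $\hbar=0$ by $O(\ep\hbar^2)$, such that, with
$$
\K=\{y\in\Sigma:\nu(y,0)\in\mathcal D_\gamma\},\qquad
\LL=\{\alpha\in\N^l:\hbar(\alpha+[0,1]^l)\cap\K\ne\emptyset\},
$$
$\E_\alpha=\E(I^\alpha,\hbar)$ and $\varrho=\exp(-\hbar^{-a})$, the following hold.

\noindent 1. For $y\in\K$ there is a canonical transformation $\Phi_y$ of $\R^{2l}$ which takes the symbol of $H$ into $\E(y,0)+\nu(y,0)\cdot(I-y)+O(|I-y|^2)$. For each $y\in\Sigma$ and each $t$, the set $\{\om\in\Omega:y\notin\K\}$ has measure $O(\gamma)$.

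\noindent 2. Let $m_y$ be the image under $\Phi_y$ of the Haar probability measure of the torus $\{I=y\}$. For $\alpha\in\LL$ there is a unit vector $u_\alpha$ such that
$$
\|(H-\E_\alpha)u_\alpha\|\le|\ep|\varrho^4,\qquad
\la u_\alpha,\Op(f)u_\alpha\ra=\int f\,dm_y+O(\hbar\|f\|_{s_0})
$$
for all $f\in\A_{s_0}$ and all $y\in\K\cap\hbar(\alpha+[0,1]^l)$.

\noindent 3. If $0\in\K$, the whole spectrum of $H$ can be labelled by $\beta\in\N^l$ so that
\begin{equation}\label{BGf}
E_\beta=E_0+\hbar\,\nu(I^0,\hbar)\cdot\beta+\ep\,O(|\beta|\hbar)^2 .
\end{equation}
\end{theorem}

Put $\kappa=|\ep|\varrho^2$ and $W_\alpha=[\E_\alpha-\kappa,\E_\alpha+\kappa]$. We call $\alpha\in\LL$ \emph{regular} if $W_\alpha$ meets no other $W_\beta$, $\beta\in\LL$, and contains exactly one eigenvalue of $H$, counted with multiplicity. By Assertion 2 and the spectral theorem, this eigenvalue $E^\alpha$ and a suitable normalized eigenfunction $\psi_\alpha$ then satisfy
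\begin{equation}\label{quant}
\bigl|E^\alpha-\E\bigl(\hbar(\alpha+\tfrac12),\hbar\bigr)\bigr|\le|\ep|\,e^{-4\hbar^{-a}},\qquad
\|\psi_\alpha-u_\alpha\|\le2e^{-2\hbar^{-a}} .
\end{equation}
Our main result is the following.

\begin{theorem}\label{T2}
Assume (A1), (A2), and either $l=2$ or (A3). The objects in Theorem \ref{T1} can be chosen so that, for each $\hbar\in(0,\hbar^*]$, there is a subset of $\Omega\times[0,1]$ of measure at most $\exp(-\hbar^{-a})$ outside which \emph{every} $\alpha\in\LL$ is regular.
\end{theorem}

\begin{corollary}\label{C1}
Under the assumptions of Theorem \ref{T2}, fix $\ep$ and $\gamma$. For almost every $(\om,t)$ there is a set $\mathcal B\subset(0,\hbar^*]$, with $|\mathcal B\cap(0,h)|\le\exp(-h^{-a}/3)$ for small $h$, such that, as $\hbar\to0$ outside $\mathcal B$:

\noindent 1. the number of eigenvalues given by (\ref{quant}) is $\hbar^{-l}(|\K|+o(1))$;

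\noindent 2. for every $y\in\K$ there are normalized eigenfunctions $\psi_\hbar$ of $H$ with $\la\psi_\hbar,\Op(f)\psi_\hbar\ra\to\int f\,dm_y$ for all $f\in\mathcal S(\R^{2l})$.

\noindent For almost every $(\om,t)$, the same conclusions hold along any sequence $\hbar_m$ prescribed in advance with $\sum\exp(-\hbar_m^{-a})<\infty$.
\end{corollary}

With no condition on the dimension or on convexity, (\ref{quant}) still accounts for most of the spectrum.

\begin{proposition}\label{P1}
Assume (A1) and (A2), and let $E^*=\eta\min_{\om\in\Omega}\min_j\om_j$. Fix $t$ and $\hbar$. Let $n(\om)$ be the number of eigenvalues of $H$ in $(-\infty,E^*]$, with multiplicity, which are not of the form $E^\alpha$ with $\alpha$ regular. Then $\int_\Omega n(\om)\,d\om=O(\gamma\hbar^{-l})$. For $\gamma=|\ep|/c$ this is a fraction $O(\ep)$ of the eigenvalues.
\end{proposition}

\noindent{\bf Remarks}
\begin{enumerate}
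\item Formula (\ref{BGf}) is that of \cite{BG}, here without the hypothesis $q=O(z^2)$. The condition $0\in\K$ says that the perturbed frequency is diophantine, as their iteration also requires (\cite{BG}, Proposition 3.1); we make no claim of analyticity in $\ep$. At energies of order one the remainder in (\ref{BGf}) is as large as the perturbation. The remainder in (\ref{quant}) is exponentially smaller than the mean level spacing $\hbar^l$, and (\ref{quant}) also identifies the eigenfunction.

\item Theorem \ref{T2} covers three situations.
\begin{itemize}
\item For $l=2$ take $g=0$. Then $q$ is arbitrary, and only $\om$ varies.
\item If $\bar q$ satisfies (A3), take $g=q$. The parameters are then the frequencies and the coupling constant $\ep(1+t)$.
\item For arbitrary $l$ and $q$, take $g=\sum_je^{-I_j-|I|}$, which satisfies (A3). The conclusion then holds for almost every perturbation on the segment $q+tg$.
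\end{itemize}
No twist condition is imposed on $q$. The boundary of $\R^l_+$ is included, so the tori may have any dimension from $0$ to $l$.

\item Near the bottom of the well, Birkhoff normal forms describe all eigenvalues in windows that shrink as $\hbar\to0$ \cite{Sj,BGP}. For special or renormalized perturbations the normal form converges \cite{GP,Az}. Quasimodes on KAM tori at fixed energy were constructed in \cite{CV,La}, and with exponentially small error in \cite{Po}. Theorem \ref{T1} is a version of those results which is uniform up to the boundary of $\R^l_+$.

Quasimodes need not be close to eigenfunctions \cite{Ar}, although Percival's picture \cite{Pe} predicts that they typically are. The closest earlier results that we know concern operators on compact manifolds. Asch and Knauf \cite{AK} show by counting that most KAM quasimodes of a periodic Schr\"odinger operator are close to eigenfunctions, and the proof of Proposition \ref{P1} is their argument. It loses a share of the quasimodes equal to the volume of the complement of the KAM set, because, as they point out, it cannot control the eigenvalues coming from that complement. Gomes \cite{Go} disproves quantum ergodicity for generic KAM systems. Gomes and Hassell \cite{GH} obtain, in dimension two and for almost all parameters, semiclassical measures with \emph{positive} mass on \emph{almost every} torus. An extension to higher dimension is given in \cite{YL}. For the operators (\ref{H}), Theorem \ref{T2} loses no quasimode, and Corollary \ref{C1} gives \emph{full} mass on \emph{every} torus of $\K$.

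\item Excluding parameters by monotonicity of eigenvalues goes back to Wegner \cite{We}, and was brought to semiclassical measures by Hassell \cite{Ha}. What is new here is the source of the monotonicity. We keep the quadratic part of the normal form as an exact operator $\sum\bY_iB_{ij}\bY_j$, where the $\bY_j$ annihilate the quasimode, and we move the parameters with the frequency of the torus held fixed. Under (A3) all other nearby eigenvalues then cross $\E_\alpha$ in the same direction, whatever the dynamics that produces them. For $l=2$ we use instead that the torus divides the energy shell, a fact exploited in Shnirelman's addendum to \cite{La}. The iteration itself follows Kolmogorov's scheme \cite{BGGS}, with the norms of \cite{BGP,BG}.

\item Some parameters must be excluded, since eigenvalues cross even when $q=\bar q$. We have not been able to decide whether Theorem \ref{T2} holds for $l\ge3$ and $g=0$ with an \emph{arbitrary} $q$. For an individual non-convex $q$ in that range we obtain only Theorem \ref{T1} and Proposition \ref{P1}.
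\end{enumerate}

\section{The Kolmogorov step}

Let $\#$ be the Weyl product and $\{f,f'\}_\hbar=\frac i\hbar(f\#f'-f'\#f)$. For $\hbar=0$ these are the pointwise product and the Poisson bracket. On plane waves of frequencies $p,p'$ they act through the kernels $e^{i\hbar\sigma/2}$ and $-\frac2\hbar\sin(\hbar\sigma/2)$, where $\sigma$ is the symplectic product of $p$ and $p'$. Put
$$
\partial_jf=\{I_j,f\}_\hbar=\sum_kik_jf_k,\qquad \ad_w=\{w,\cdot\}_\hbar .
$$
We have $\|\Op(f)\|\le\|f\|_s$, and $\Op(f_k)$ maps $\varphi_\beta$ to a multiple of $\varphi_{\beta+k}$.

For $y\in\Sigma'$ we measure the distance to the torus by $J_j=I_j-y_j$ and by its bounded substitute
$$
Y_j=\frac{(1+y_j)J_j}{1+I_j}.
$$
Direct computation gives
\begin{equation}\label{Y}
J_j-Y_j=\frac{J_j^2}{1+I_j},\qquad Y_j':=\frac{dY_j}{dI_j}=1+Y_jZ_j,\qquad Z_j:=\frac{Y_j}{(1+y_j)^2}-\frac2{1+y_j}.
\end{equation}
Let $\bJ_j,\bY_j$ be the same functions of the operator $\bI_j$, and let $Y_j^\hbar$ be the Weyl symbol of $\bY_j$.

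All symbols will depend on the parameters
$$
(\om,t,y,\hbar)\in\R^l\times[0,1]\times\Sigma'\times[-h,h],
$$
with $h$ small. We let $|f|_s$ be the supremum over this set of the $\A_s$ norms of $f$ and of its derivatives of order at most two with respect to $\gamma\partial_\om$, $\partial_t$, $\partial_y$, $h\partial_\hbar$. This norm does not increase when $h$ decreases. For scalar functions of the parameters we omit the index $s$. Throughout, $s_0/4\le s-\delta<s\le s_0$, and $d$ is an exponent depending only on $l$ and $\tau$, which may be enlarged finitely many times.

\begin{lemma}\label{calc}
1. The product $\#$, the bracket $\{\cdot,\cdot\}_\hbar$, their classical versions, and $\partial_j$ are bounded from $|\cdot|_s$ to $|\cdot|_{s-\delta}$, with norm at most $C\delta^{-d}$.

\noindent 2. The difference between $\#$ or $\{\cdot,\cdot\}_\hbar$ and its classical version has norm at most $Ch\delta^{-d}$.

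\noindent 3. $|\ad_w^mf|_{s-\delta}\le C\delta^{-d}\,m!\,(C\delta^{-2}|w|_s)^m|f|_s$ for $m\ge1$.
\end{lemma}
{\bf Proof.} The kernels are invariant under $\Psi_\phi$, so angular orders add. The kernels and their $\hbar$-derivatives grow polynomially in the frequencies, and a factor $|p|^j$ or $|k|^j$ costs $C\delta^{-j}$. This gives 1. In 2 the kernel vanishes at $\hbar=0$, which gives the factor $h$.

For 3, let $p^0$ be the frequency of $f$, let $p^1,\dots,p^m$ be those of the copies of $w$, and put $P=\sum_{i=0}^m|p^i|$. Up to sign the kernel is $\prod_{i=1}^m\frac2\hbar\sin(\hbar\sigma_i/2)$, with $|\sigma_i|\le|p^i|P$. Its $j$-th $\hbar$-derivative is at most $P^{m+2j}\prod_{i\ge1}|p^i|$. Now use
$$
P^me^{-\delta P/3}\le m!(3/\delta)^m,\qquad |p^i|e^{-\delta|p^i|/3}\le3/\delta,\qquad P^{2j}e^{-\delta P/3}\le C\delta^{-2j},
$$
and the Leibniz rule. \qed

The next lemma is proved in the Appendix.

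\begin{lemma}\label{div}
1. $Y_j^\hbar$ is real and even in $\hbar$, $|Y_j|_{s_0}\le C$, and $|Y^\hbar_j-Y_j|_{s_0}\le Ch$.

\noindent 2. Every real $f=\bar f$ can be written as
$$
f=f(y)+\nabla f(y)\cdot Y+\sum_{i,j}b^f_{ij}Y_iY_j ,
$$
where $b^f_{ij}=b^f_{ji}$ is a real function of $I$, linear in $f$, and
$$
|f(y)|+|\nabla f(y)|+|b^f|_{s-\delta}\le C\delta^{-d}|f|_s .
$$

\noindent 3. For $f\in\A_s$ and all $\beta\in\N^l$, $\la\varphi_\beta,\Op(f)\varphi_\beta\ra=\bar f(I^\beta)+O(\hbar^2\|f\|_s)$. The derivatives of $\bar f$ in $I$ of order at most two are $O(\|f\|_s)$ on $\R^l_+$.
\end{lemma}

For $\lambda\in\R^l$ and a symmetric matrix $b$ of real symbols, put
$$
S_\hbar(\lambda,b)=\lambda\cdot Y^\hbar+\sum_{i,j}Y_i^\hbar\#b_{ij}\#Y_j^\hbar .
$$
Complex conjugation and the substitution $\hbar\to-\hbar$ both reverse the order of Weyl products. Hence $S_\hbar(\lambda,b)$ is real, and it is even in $\hbar$ if $\lambda$ and $b$ are. The normal form will be $\om\cdot J+S_\hbar(\lambda,b)$, and its frequency is $\nu=\om+\lambda$.

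\begin{proposition}\label{step}
There are $C$ and $d$ with the following property. Let $\lambda,b,r$ be real and even in $\hbar$, with $|\lambda|+|b|_s\le\gamma$ and $C\delta^{-d}|r|_s\le\gamma$. Let $K\ge1$. Then there are $w,\mu',\lambda',b',r_+$, real, even in $\hbar$ and defined for all values of the parameters, such that
\begin{align}
\gamma|w|_{s-\delta}+|\mu'|+|\lambda'|+|b'|_{s-\delta}&\le C\delta^{-d}|r|_s,\label{e1}\\
|r_+|_{s-\delta}&\le C\delta^{-d}\bigl(e^{-K\delta/C}+h+|r|_s/\gamma\bigr)|r|_s .\label{e2}
\end{align}
At those values of the parameters where
\begin{equation}\label{nr}
|\nu\cdot k|\ge\tfrac12\gamma|k|^{-\tau}\qquad(0<|k|\le K),
\end{equation}
one has
\begin{equation}\label{conj}
e^{\ad_w}\bigl(\om\cdot J+S_\hbar(\lambda,b)+r\bigr)=\mu'+\om\cdot J+S_\hbar(\lambda+\lambda',b+b')+r_+ .
\end{equation}
If $\lambda=0$ and $b=0$, then $(\mu',\lambda',b')=(\bar r(y),\nabla\bar r(y),b^{\bar r})$.
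\end{proposition}
{\bf Proof.} We solve the classical linearized equation, and leave the quantum corrections in the new remainder. Only a bounded number of operations occur, and we divide the loss $\delta$ equally among them.

Let $\chi$ be smooth and even, with $\chi(u)=0$ for $|u|\le\frac14$ and $\chi(u)=1$ for $|u|\ge\frac12$. Define
$$
\Gamma f=\sum_{0<|k|\le K}\frac{\chi(\nu\cdot k\,|k|^\tau/\gamma)}{i\,\nu\cdot k}f_k,\qquad Tf=\sum_{|k|>K}f_k .
$$
The rescaled derivatives of $\nu$ are $O(\gamma)$. Hence the multipliers of $\gamma\Gamma$ and of $\nu\cdot\partial\,\Gamma$ have norm at most $C|k|^{3\tau+2}$, and both operators have norm at most $C\delta^{-d}$. The norm of $T$ is at most $e^{-K\delta/C}$. Under (\ref{nr}), $\nu\cdot\partial\,\Gamma f=f-\bar f-Tf$.

Put $L_i=\lambda_iZ_i\partial_i+2\sum_jb_{ij}Y_j'\partial_j$. This operator has norm at most $C\gamma\delta^{-d}$ and commutes with multiplication by functions of $I$. By (\ref{Y}), for $w=w_0+\sum_iY_iw_i$,
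\begin{multline*}
\{\om\cdot J+S_0(\lambda,b),w\}_0=\nu\cdot\partial w_0+\sum_iY_i(\nu\cdot\partial w_i+L_iw_0)\\
+\sum_{i,j}Y_iY_j\bigl(L_iw_j+\{b_{ij},w\}_0\bigr).
\end{multline*}
Choose $w_0=\Gamma r$ and $w_i=-\Gamma L_iw_0$. Apply Lemma \ref{div} to
$$
f=\bar r-\sum_iY_i\,\overline{L_iw_0}.
$$
Set $\mu'=f(y)$ and $\lambda'=\nabla f(y)$, and let $b'$ be the symmetric part of $b^f_{ij}-L_iw_j-\{b_{ij},w\}_0$. Then (\ref{e1}) holds, and so does the last assertion of the proposition. Under (\ref{nr}),
\begin{equation}\label{lin}
r-\{\om\cdot J+S_0(\lambda,b),w\}_0=\mu'+S_0(\lambda',b')+r^{(1)},
\end{equation}
where $r^{(1)}:=Tr-\sum_iY_i\,TL_iw_0$.

Next let
$$
F=\{\om\cdot J+S_\hbar(\lambda,b),w\}_\hbar=\nu\cdot\partial w-\lambda\cdot\partial w+\{S_\hbar(\lambda,b),w\}_\hbar .
$$
By the bound on $\nu\cdot\partial\,\Gamma$, the norm of $F$ is at most $C\delta^{-d}|r|_s$. For all values of the parameters define $r_+=r^{(1)}+r^{(2)}+r^{(3)}$, where
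\begin{align*}
r^{(2)}&=\{S_0(\lambda,b),w\}_0-\{S_\hbar(\lambda,b),w\}_\hbar+S_0(\lambda',b')-S_\hbar(\lambda',b'),\\
r^{(3)}&=\sum_{m\ge1}\ad_w^m\Bigl(\frac r{m!}-\frac F{(m+1)!}\Bigr).
\end{align*}
The bound on $T$ and Lemmas \ref{calc} and \ref{div} show that $r^{(1)},r^{(2)},r^{(3)}$ contribute the three terms of (\ref{e2}), in this order. The left side of (\ref{conj}) equals $\om\cdot J+S_\hbar(\lambda,b)+r-F+r^{(3)}$, so (\ref{conj}) follows from (\ref{lin}). Every operation used preserves reality and evenness in $\hbar$. \qed

\section{Iteration}

We may assume $d\ge2\tau+2$. Fix $\vartheta\in(0,\frac13]$ and put, for $n\ge0$,
$$
\delta_n=\frac{s_0}{4(n+1)^2},\quad s_{n+1}=s_n-\delta_n,\quad K_n=K_0(n+1)^3,\quad h_n=\frac{h_0}{(n+1)^{2d}} .
$$
Then $s_n>s_0/2$. The constants are chosen in the order $\vartheta$, $K_0$, $h_0$, $c$, $\hbar^*$. Constants denoted by $C$ do not depend on these choices.

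Start from $\mu_0=0$, $\lambda_0=0$, $b_0=0$ and $r_0=\ep(q+tg)$. At step $n$ apply Proposition \ref{step} with $(s,\delta,K,h)=(s_n,\delta_n,K_n,h_n)$. Call the generator $w_n$, add $(\mu',\lambda',b')$ to $(\mu_n,\lambda_n,b_n)$, and set $r_{n+1}=r_+$. If $K_0$ is large and $h_0,c$ are small, then
$$
C\delta_n^{-d}\bigl(e^{-K_n\delta_n/C}+h_n+Cc\,3^{-n}\bigr)\le\vartheta\qquad\text{for all }n .
$$
By induction, $|r_n|_{s_n}\le C|\ep|\vartheta^n$ and
\begin{equation}\label{inc}
\gamma|w_n|_{s_{n+1}}+|\mu_{n+1}-\mu_n|+|\lambda_{n+1}-\lambda_n|+|b_{n+1}-b_n|_{s_{n+1}}\le C(n+1)^{2d}\vartheta^n|\ep| .
\end{equation}
In particular $|\lambda_n|+|b_n|_{s_n}\le C|\ep|\le\gamma$, so the induction can be continued.

For a given $\hbar>0$ we can perform $N=\lfloor(h_0/\hbar)^{1/2d}\rfloor$ steps. For $\hbar=0$ we take $N=\infty$. From now on $(\mu,\lambda,b)=(\mu_N,\lambda_N,b_N)$, and we define
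$$
\E(y,\hbar)=\om\cdot y+\mu,\qquad\nu(y,\hbar)=\om+\lambda,\qquad a=1/(4d).
$$
Since $N$ is of order $\hbar^{-2a}$, any quantity $Ce^{-N/C}$ is at most $\varrho^4$ when $\hbar^*$ is small. The increments in (\ref{inc}) are even in $\hbar$, so the $n$-th one differs from its value at $\hbar=0$ by at most $C(\hbar/h_n)^2(n+1)^{2d}3^{-n}|\ep|$. Summing over $n$ shows that $\E$ and $\nu$ differ from their values at $\hbar=0$ by $O(\ep\hbar^2)$. We also record that
\begin{equation}\label{der}
\|\partial_\om(\lambda,b)\|+|\partial_\om\partial_y\mu|\le Cc,\qquad
\|\partial_t(\lambda,b)-\ep(\nabla\bar g(y),b^{\bar g})\|\le C\vartheta|\ep| ,
\end{equation}
where $b$ is measured in $\A_{s_0/2}$. The second bound holds because step $0$ contributes exactly $\ep(\nabla\bar g(y),b^{\bar g})$ to the $t$-derivative. By the first bound, $\om\mapsto\nu$ is a diffeomorphism of $\R^l$ whose derivative is close to the identity.

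Let $\NN$ be the set of those $\alpha$ for which the cube $\hbar(\alpha+[0,1]^l)$ meets $\Sigma$. It contains $\LL$ and has at most $C\hbar^{-l}$ elements. For $\alpha\in\NN$ take $y=I^\alpha$, put $B_{ij}=\Op(b_{ij})$, and define
\begin{equation}\label{M}
M_\alpha=\Op\bigl(\om\cdot J+S_\hbar(\lambda,b)\bigr)=\nu\cdot\bJ+X,\qquad
X=-\lambda\cdot(\bJ-\bY)+\sum_{i,j}\bY_iB_{ij}\bY_j .
\end{equation}
This operator is defined whether or not $\alpha\in\LL$. It is self-adjoint on $D(P_0)$, and $M_\alpha\varphi_\alpha=0$ exactly.

Let $V=\min(|\bJ|,|\bJ|^2)$, where $|\bJ|=\sum|\bJ_j|$. By (\ref{Y}), both $|\bJ_j-\bY_j|$ and $\bY_j^2$ are at most $CV$. Therefore
\begin{equation}\label{X}
X=V^{1/2}\Bigl(\sum_{m\in\Z^l}X_m\Bigr)V^{1/2},\qquad\sum_me^{s_0|m|/2}\|X_m\|\le C|\ep|,
\end{equation}
where $X_m$ maps $\varphi_\beta$ to a multiple of $\varphi_{\beta+m}$. More generally, the expression for $X$ in (\ref{M}) is linear in $(\lambda,b)$, and as a quadratic form it is bounded by $C\|(\lambda,b)\|\,V$.

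\begin{proposition}\label{NF}
Let $\alpha\in\LL$. Then $\nu(I^\alpha,\hbar)$ satisfies (\ref{nr}) with $K=K_N$, and there is a unitary operator $U_\alpha$ such that
$$
U_\alpha HU_\alpha^{-1}=\E_\alpha+M_\alpha+R_\alpha,\qquad\|R_\alpha\|\le|\ep|\varrho^4 .
$$
\end{proposition}
{\bf Proof.} Let $y^*\in\K$ lie in the cube of $\alpha$, and put $\nu_n=\om+\lambda_n$. By (\ref{inc}), for $0\le n\le N$,
$$
|\nu_n(I^\alpha,\hbar)-\nu(y^*,0)|\le C|\ep|\Bigl(\frac\hbar{h_0}+2^{-n}\Bigr)\le\frac{Cc\gamma}{(n+1)^{2d}}\le\frac\gamma2K_n^{-\tau-1}
$$
if $c$ is small. Since $\nu(y^*,0)\in\mathcal D_\gamma$, condition (\ref{nr}) holds for $\nu_n$ with $K=K_n$. Hence (\ref{conj}) holds at every step.

The operator $\Op(w_n)$ is bounded and self-adjoint, and its commutators with the $\bI_j$ are bounded. So $e^{i\Op(w_n)/\hbar}$ preserves $D(P_0)$, and conjugation by it acts on symbols as $e^{\ad_{w_n}}$. Take
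$$
U_\alpha=e^{i\Op(w_{N-1})/\hbar}\cdots e^{i\Op(w_0)/\hbar},\qquad R_\alpha=\Op(r_N).
$$
\qed

\noindent{\bf Proof of Theorem \ref{T1}.}
1. For $\hbar=0$ and $y\in\K$ the argument just given applies to all $n$, and $e^{\ad_{w_n}}$ is composition with the time-one flow of $w_n$. By (\ref{inc}) the $C^j$ norms of the $w_n$ are summable for every $j$. Hence the products of these flows, and their inverses, converge. The limit $\Phi_y$ takes the symbol of $H$ into $\E(y,0)+\om\cdot J+S_0(\lambda,b)$, which has the stated form. The complement of $\mathcal D_\gamma$ in a bounded set has measure $O(\gamma)$, because $\tau>l-1$. The diffeomorphism $\om\mapsto\nu$ transfers this bound to $\om$.

2. Put $u_\alpha=U_\alpha^{-1}\varphi_\alpha$. The first estimate follows from Proposition \ref{NF}. For the second, let $f^0=f$ and $f^{n+1}=e^{\ad_{w_n}}f^n$. Lemma \ref{calc} and (\ref{inc}) give
$$
|f^{n+1}-f^n|_{s_{n+1}-s_0/4}\le C2^{-n}\|f\|_{s_0}.
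$$
Hence $f^N$, taken at the parameters $(I^\alpha,\hbar)$, differs in $\A_{s_0/4}$ by $O(\hbar\|f\|_{s_0})$ from $f^\infty=f\circ\Phi_y$, taken at $(y,0)$. By Lemma \ref{div},
$$
\la u_\alpha,\Op(f)u_\alpha\ra=\la\varphi_\alpha,\Op(f^N)\varphi_\alpha\ra=\overline{f\circ\Phi_y}\,(y)+O(\hbar\|f\|_{s_0}).
$$

3. Take $\alpha=0$. Then $\bJ_j\ge0$, so $V\le C\theta(\nu\cdot\bJ)$ with $\theta(u)=u^2/(1+u)$. By (\ref{X}), $M_0$ lies between the operators $\nu\cdot\bJ\pm C|\ep|\theta(\nu\cdot\bJ)$, and both are increasing functions of $\nu\cdot\bJ$. Label the eigenvalues of $H$ in the same order as the numbers $\nu\cdot\beta$. The min-max principle gives
$$
E_\beta=\E_0+\hbar\nu\cdot\beta+O(\ep|\hbar\beta|^2)+O(\ep\varrho^4).
$$
Subtract the case $\beta=0$, and use $\varrho^4\le|\hbar\beta|^2$ for $\beta\ne0$. \qed

\section{Separation of the eigenvalues}

We first separate the numbers $\E_\alpha$ from one another.

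\begin{lemma}\label{sep}
For each $t$, the windows $W_\alpha$, $\alpha\in\NN$, are pairwise disjoint for all $\om\in\Omega$ outside a set of measure at most $C\kappa\hbar^{-2l-1}$.
\end{lemma}
{\bf Proof.} For $\alpha\ne\beta$ choose $j$ so that $|\alpha_j-\beta_j|$ is largest. By (\ref{der}),
$$
|\partial_{\om_j}(\E_\alpha-\E_\beta)-\hbar(\alpha_j-\beta_j)|\le Cc\hbar|\alpha-\beta|\le\tfrac12\hbar|\alpha_j-\beta_j| .
$$
So $|\E_\alpha-\E_\beta|\le2\kappa$ only on a set of measure $C\kappa/\hbar$. Sum over the pairs. \qed

\noindent{\bf Proof of Proposition \ref{P1}.} The set excluded in Lemma \ref{sep} contributes $O(\ep\hbar^{-l})$ to the integral, so let $\om$ lie outside it. Let $n_H$ be the number of eigenvalues in $(-\infty,E^*]$. Let $A$ be the set of $\alpha\in\LL$ with $\om\cdot I^\alpha\le E^*-C|\ep|$.

The windows $W_\alpha$, $\alpha\in A$, are disjoint, lie below $E^*$, and each contains an eigenvalue. At most $n_H-\#A$ of them contain more than one, so $n(\om)\le2(n_H-\#A)$. By min-max,
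$$
n_H-\#A\le\#\{\alpha:|\om\cdot I^\alpha-E^*|\le C|\ep|\}+\#\{\alpha:I^\alpha\in\Sigma\setminus\K\}.
$$
Only $C\hbar^{-l}$ labels can occur on the right, and each occurs for a set of $\om$ of measure $O(\gamma)$. \qed

To prove Theorem \ref{T2} we must separate $\E_\alpha$ from all the remaining spectrum. For a unit vector $\psi$ we write $\la A\ra=\la\psi,A\psi\ra$.

\begin{lemma}\label{weg}
Let $A(u)$, with $u$ in an interval, be self-adjoint operators on the closed span of some set of Hermite functions. Assume that $A(u)$ is $C^1$ as a map into the bounded operators from $D(P_0)$ to $L^2$, and that $A(u)\ge|\bI|/C-C$. Assume also that $\la\dot A(u)\ra\ge v>0$ for every unit eigenvector of $A(u)$ with eigenvalue in $[-3\kappa,3\kappa]$. Then the set of $u$ for which $A(u)$ has spectrum in $[-3\kappa,3\kappa]$ has measure at most $C\hbar^{-l}\kappa/v$. The same holds if $\la\dot A(u)\ra\le-v$ for all such eigenvectors.
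\end{lemma}
{\bf Proof.} The ordered eigenvalues $e_m(u)$ are locally Lipschitz, and by min-max at most $C\hbar^{-l}$ of them ever enter $[-3\kappa,3\kappa]$. Where $e_m$ is differentiable, first-order perturbation theory gives $\dot e_m=\la\dot A\ra$ for some unit eigenvector. The function $\max(-3\kappa,\min(e_m,3\kappa))$ therefore has derivative at least $v$ almost everywhere on $\{|e_m|\le3\kappa\}$, and derivative $0$ elsewhere. Its total increase is at most $6\kappa$. \qed

\noindent{\bf Proof of Theorem \ref{T2}.} Fix $\alpha\in\NN$, and let $M'$ be the restriction of $M_\alpha$ to $\varphi_\alpha^\perp$. Suppose that $\alpha\in\LL$ and that $M'$ has no spectrum in $[-2\kappa,2\kappa]$. Then, by Proposition \ref{NF} and min-max, $W_\alpha$ contains exactly one eigenvalue of $H$. We shall prove that
\begin{equation}\label{goal}
\bigl|\{(\om,t):\ \alpha\in\LL,\ \mathrm{Spec}\,M'\cap[-2\kappa,2\kappa]\ne\emptyset\}\bigr|\le C\varrho^2\hbar^{-l-2}.
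\end{equation}
Summing over $\alpha$ and adding the set of Lemma \ref{sep} gives an exceptional set of measure at most $C\varrho^2\hbar^{-2l-2}\le\varrho$, as required.

We use $(\nu,t)$ as coordinates in place of $(\om,t)$, with $\nu$ in a cube slightly larger than $\Omega$. By (\ref{der}) this changes measures by a bounded factor. Note that $|\bJ|\ge\hbar$ and $V\ge\hbar^2$ on $\varphi_\alpha^\perp$, and that $3\kappa\le|\ep|\hbar^2$.

\medskip
\noindent\emph{The case (A3).} We vary $t$ at fixed $\nu$. Then $\dot\om=-\dot\lambda=O(\ep)$, and (\ref{der}) gives
$$
\|(\dot\lambda,\dot b)-\ep(\nabla\bar g(y),b^{\bar g})\|\le C(\vartheta+c)|\ep|,\qquad y=I^\alpha .
$$
By Lemma \ref{div}, $\Op(b_{ij}^{\bar g})$ is diagonal and equals $b^{\bar g}_{ij}(\bI)+O(\hbar^2)$, and
$$
-\nabla\bar g(y)\cdot(J-Y)+\sum_{i,j}b^{\bar g}_{ij}Y_iY_j=\bar g(I)-\bar g(y)-\nabla\bar g(y)\cdot J=:G(I).
$$
Since $\nu\cdot\bJ$ does not move, (\ref{M}) yields
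\begin{equation}\label{Mdot}
\ep^{-1}\dot M_\alpha\ge G(\bI)-C(\vartheta+c+\hbar)|\bJ|^2 .
\end{equation}

We claim that there are $c_1,C_1>0$, depending only on $g,\Omega,\eta$, such that
\begin{equation}\label{G}
G(I)\ge2c_1|J|^2-C_1(\nu\cdot J)^2\qquad\text{for all }I\in\R^l_+ .
\end{equation}
Indeed, by (A3) and compactness,
$$
\nabla^2\bar g(I')[\zeta,\zeta]\ge4c_1|\zeta|^2-C(\nu\cdot\zeta)^2
$$
for all $\zeta\in\R^l$, all $\nu$ near $\Omega$, and all $I'\in\R_+^l$ with $\nu\cdot I'\le\eta\max_j\nu_j+2\delta$, where $\delta>0$ is small and fixed. If $\nu\cdot J\le\delta$, the segment from $y$ to $I$ lies in this region, and Taylor's formula gives (\ref{G}). If $\nu\cdot J>\delta$, then $|J|\le C(\nu\cdot J+1)\le C'\nu\cdot J$, and (\ref{G}) follows from $|G|\le C|J|^2$.

Now let $M'\psi=e\psi$ with $\|\psi\|=1$ and $|e|\le3\kappa$. The $\bY_j$ are bounded, and $|\bY_j|+|\bJ_j-\bY_j|\le C|\bJ|$. Hence
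$$
\|\nu\cdot\bJ\psi\|\le|e|+\|X\psi\|\le C|\ep|\,\|\,|\bJ|\psi\| .
$$
Combine this with (\ref{Mdot}) and (\ref{G}). For $\vartheta,c,\hbar^*$ small we obtain
$$
\ep^{-1}\la\dot M'\ra\ge c_1\la|\bJ|^2\ra\ge c_1\hbar^2 .
$$
Lemma \ref{weg} with $v=c_1|\ep|\hbar^2$, followed by integration in $\nu$, gives (\ref{goal}).

\medskip
\noindent\emph{The case $l=2$.} Fix $t$, and index the Hermite functions by $k=\beta-\alpha$, so that $\bJ=\hbar k$. Let $\Pi_+$ project on the indices with $k_1>k_2$, and $\Pi_-$ on those with $k_1\le k_2$, $k\ne0$. Let $M_\pm$ be the compression of $M_\alpha$ to the range of $\Pi_\pm$. Since $\nu_1,\nu_2>0$,
\begin{equation}\label{geom}
|k|\le C\bigl(|k_1-k_2|+|\nu\cdot k|\bigr).
\end{equation}

We first treat the two halves separately. Vary $\nu$ in the direction $(1,-1)$. By (\ref{der}), $\dot M_\alpha=\bJ_1-\bJ_2+\dot X$ with $|\la\dot X\ra|\le Cc\la|\bJ|\ra$. Let $\psi$ be a unit eigenvector of $M_\pm$ with eigenvalue $e$, $|e|\le3\kappa$. Pair the eigenvalue equation with $\mathrm{sgn}(\nu\cdot\bJ)\psi$. By (\ref{X}),
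$$
\la|\nu\cdot\bJ|\ra\le|e|+C|\ep|\la V\ra\le C|\ep|\la|\bJ|\ra .
$$
Together with (\ref{geom}) this gives $\pm\la\bJ_1-\bJ_2\ra\ge\la|\bJ|\ra/C$, and hence $\pm\la\dot M_\pm\ra\ge\hbar/C$. By Lemma \ref{weg}, outside a set of $\nu$ of measure $C\kappa\hbar^{-3}$ neither $M_+$ nor $M_-$ has spectrum in $[-3\kappa,3\kappa]$.

It remains to show that the two halves are almost decoupled. Let $\alpha\in\LL$, and let $M'\psi=e\psi$ with $\|\psi\|=1$ and $|e|\le2\kappa$. Let $\Pi$ project on the strip $\{k\ne0:|k_1-k_2|\le N\}$. On this strip
\begin{equation}\label{strip}
|\nu\cdot\bJ|\ge\gamma V/C .
\end{equation}
For $|k|\ge C_2N$, with $C_2$ large, this follows from (\ref{geom}). For $|k|\le C_2N\le K_N$, Proposition \ref{NF} gives
$$
\hbar|\nu\cdot k|\ge\tfrac12\gamma\hbar|k|^{-\tau}\ge\gamma\hbar^2|k|^2/C,
$$
because $\hbar N^{\tau+2}\le1$.

Put $\phi(k)=\frac{s_0}2\max(N-|k_1-k_2|,0)$ and $\zeta=V^{1/2}e^\phi\psi$. We have $|\phi(k+m)-\phi(k)|\le s_0|m|/2$, so (\ref{X}) gives $\|e^\phi(\sum X_m)e^{-\phi}\|\le C|\ep|$. Pair the eigenvalue equation with $\Pi\,\mathrm{sgn}(\nu\cdot\bJ)e^{2\phi}\psi$. Using (\ref{strip}) and $|e|\le|\ep|\hbar^2$, we find
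$$
\frac\gamma C\|\Pi\zeta\|^2\le C|\ep|\,\|\Pi\zeta\|\,\|\zeta\| .
$$
Outside the strip $\phi=0$, so $\|(1-\Pi)\zeta\|^2\le\la|\bJ|\ra\le C$. Since $|\ep|\le c\gamma$, it follows that $\|\zeta\|\le C$. In particular $\|e^\phi\bY_j\psi\|\le C$.

A shift $m$ that carries $k$ from one half to the other satisfies $|m|\ge|k_1-k_2|$, and hence $s_0|m|/2+\phi(k)\ge s_0N/2$. Therefore $\|\Pi_\pm B_{ij}\Pi_\mp e^{-\phi}\|\le C|\ep|e^{-s_0N/2}$, and
$$
\|(M_\pm-e)\Pi_\pm\psi\|=\Bigl\|\sum_{i,j}\bY_i\Pi_\pm B_{ij}\Pi_\mp\bY_j\psi\Bigr\|\le C|\ep|e^{-s_0N/2}\le\kappa/2 .
$$
One of the vectors $\Pi_\pm\psi$ has norm at least $1/2$. So $M_+$ or $M_-$ has spectrum in $[-3\kappa,3\kappa]$, which proves (\ref{goal}). \qed

\noindent{\bf Proof of Corollary \ref{C1}.} Let $\mathcal B$ be the set of $\hbar$ for which some $\alpha\in\LL$ is not regular. By Theorem \ref{T2} and Fubini's theorem, the integral of $|\mathcal B\cap(0,1/m)|$ over $(\om,t)$ is at most $e^{-m^a}$. By Markov's inequality and the Borel--Cantelli lemma, for almost every $(\om,t)$ we have $|\mathcal B\cap(0,1/m)|\le e^{-m^a/2}$ for all large $m$. This gives the bound on $\mathcal B$. For a prescribed sequence $\hbar_m$, the Borel--Cantelli lemma applies directly.

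Since $\K$ is compact, $\hbar^l\#\LL\to|\K|$, which is Assertion 1. For Assertion 2 take $\psi_\hbar=\psi_\alpha$, where the cube of $\alpha$ contains $y$. By (\ref{quant}) and Theorem \ref{T1}, the convergence holds for $f\in\A_{s_0}$. This space contains all polynomials times $e^{-|z|^2/2}$, which are dense in $\mathcal S$, and $\|\Op(f)\|\le\|\widehat f\|_{L^1}$. \qed

\appendix
\section{Appendix: proof of Lemma \ref{div}}

\noindent\emph{Division.} Let $\Lambda(u)=\sum_n(-u/2)^n/n!^2$. The angular average of $e^{ip\cdot z}$ is $\prod_j\Lambda(|p_j|^2I_j)$. Hence every $f=\bar f$ in $\A_s$ has the form
\begin{equation}\label{rad}
f(I)=\int\prod_j\Lambda(|p_j|^2I_j)\,d\widehat f(p).
\end{equation}
Comparing power series, one finds
\begin{equation}\label{sphere}
\Lambda^{(m)}(|\zeta|^2/2)=\frac{(-1/2)^m}{m!}\int_{S^{2m+1}}e^{iv\cdot\zeta}\,dv,\qquad\zeta\in\R^{2m+2},
\end{equation}
where $dv$ is the uniform probability measure. In particular $|\Lambda^{(m)}|\le1$ on $\R_+$, which bounds the derivatives of $\bar f$ as claimed in Assertion 3.

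Let $y\in\R_+^l$ be arbitrary. For $\rho\ge0$,
$$
\Lambda(\rho^2I_j)-\Lambda(\rho^2y_j)=J_j\,\rho^2\int_0^1\Lambda'\bigl(\rho^2(uI_j+(1-u)y_j)\bigr)\,du .
$$
Apply (\ref{sphere}) with $\zeta=\rho\,(\sqrt u\,z_j,\sqrt{2(1-u)y_j},0,\dots)$. It shows that the integrand, as a function of $z_j$, is the Fourier transform of a measure of mass at most $1$ supported in the disc of radius $\rho$. The same is true with $\Lambda^{(m)}$, $m\ge1$, in place of $\Lambda'$. Replacing the $I_j$ by the $y_j$ in (\ref{rad}), one at a time, we obtain
\begin{equation}\label{Jdiv}
f=f(y)+\sum_jJ_jF_j,\qquad\|F_j\|_{s-\delta}\le C\delta^{-2}\|f\|_s,\qquad\|J_jF_j\|_s\le2\|f\|_s .
\end{equation}
Each $F_j$ is a function of $I$, and the bounds are uniform in $y$. Each $y$-derivative of $F_j$ or of $J_jF_j$ brings a factor $|p|^2$, and so costs a further $C\delta^{-2}$. Since $J_j=Y_j\bigl(1+J_j/(1+y_j)\bigr)$, we have
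$$
f=f(y)+\sum_jY_j\Bigl(F_j+\frac{J_jF_j}{1+y_j}\Bigr).
$$
Apply this formula again to each coefficient of $Y_j$, and symmetrize. The linear coefficient is $\nabla f(y)$ because $Y_j'=1$ at $I=y$. This proves Assertion 2.

\medskip
\noindent\emph{Matrix elements.} Only $\bar f$ contributes to $\la\varphi_\beta,\Op(f)\varphi_\beta\ra$. For a function $F$ of $I$, the Weyl product with a quadratic symbol is
\begin{equation}\label{quadr}
I_j\#F=I_jF-\frac{\hbar^2}8\Delta_{z_j}F .
\end{equation}
Use (\ref{Jdiv}) for $\bar f$ with $y=I^\beta$. Then $\Op(J_jF_j)=\bJ_j\Op(F_j)+O(\hbar^2\|f\|_s)$ in operator norm, and $\bJ_j\varphi_\beta=0$. This proves Assertion 3.

\medskip
\noindent\emph{The symbol of $\bY_j$.} We have $Y_j=(1+y_j)-(1+y_j)^2F$, where $F=(1+I_j)^{-1}$. The Fourier transform of $F$ in $z_j$ is a Macdonald function, which is integrable and decays like $e^{-\sqrt2|p_j|}$. So $F\in\A_s$ for every $s<\sqrt2$. By (\ref{quadr}), the Weyl symbol of $(1+\bI_j)^{-1}$ is
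$$
F\#\sum_{m\ge0}\Bigl(\frac{\hbar^2}8\Delta_{z_j}F\Bigr)^{\#m}.
$$
For small $|\hbar|$ this series converges in $\A_{6/5}$, on which $\#$ has norm at most $1$. Its sum is smooth in $\hbar$ with values in $\A_1$, and equals $F$ at $\hbar=0$. It is real and even in $\hbar$, because functions of $I$ commute under $\#$. This proves Assertion 1. \qed

\end{document}
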